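# The exact rate of relaxation for the Landau–Coulomb equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast solutions of the nonlinear Landau equation with Coulomb interaction approach equilibrium, when the initial datum has a thinner tail than the limiting Maxwellian. At leading order in the exponent, the $L^p$ distance is $\exp(-(9t^2/20)^{1/3})$ and the relative entropy is $\exp(-(9t^2/5)^{1/3})$. Both constants come from an eikonal equation in the speed variable. The result holds for spatially homogeneous solutions of any size, and on the torus for every regular solution that converges to equilibrium.

**Résumé. Le taux exact de relaxation pour l'équation de Landau–Coulomb.** Nous déterminons l'exposant et la constante qui régissent le retour à l'équilibre, lorsque la donnée initiale décroît plus vite que la maxwellienne limite. Le résultat vaut sans hypothèse de petitesse dans le cas homogène.

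## Version française abrégée

L'opérateur de Landau–Coulomb linéarisé n'a pas de trou spectral, et la relaxation est gouvernée par les vitesses d'ordre $t^{1/3}$. À cette échelle, la phase $-\log|f-M|$ est décrite par une solution explicite de l'équation de Hamilton–Jacobi (2), qui ne dépend que du temps et du module de la vitesse. La majoration de $|f-M|$ résulte d'une estimation d'énergie dont le poids est construit sur cette solution. La minoration utilise une fonction test corrigée, puis la symétrie de l'opérateur linéarisé.

## 1. Large-velocity limit and the rate of relaxation

We study the Landau equation on the torus $\mathbb T^3=\mathbb R^3/2\pi\mathbb Z^3$, equipped with its normalized measure:
$$
\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot\int_{\mathbb R^3} a(v-w)\big(f(w)\nabla f(v)-f(v)\nabla f(w)\big)\,dw,
\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big). \tag{1}
$$
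We normalize $\iint(1,v,|v|^2)f\,dx\,dv=(1,0,3)$, so that the equilibrium is $M=(2\pi)^{-3/2}e^{-|v|^2/2}$. Write $r=|v|$, $\langle v\rangle=\sqrt{1+r^2}$, and
$$
H(t)=\iint f\log\frac fM\,dx\,dv,\qquad \delta(t)=\sup_{x,v}\,\langle v\rangle^6|f-M| .
$$
A solution $f\ge0$ is called *regular* if it is smooth and every $\langle v\rangle^k\partial^j_{x,v}f$ is bounded on bounded time intervals.

A particle of speed $r$ needs a time of order $r^3$ to slow down. This suggests the scaling $(t,v)\to(t/\varepsilon^3,v/\varepsilon)$ and the Hopf–Cole transformation
$$
|f-M|\big(t/\varepsilon^3,x,v/\varepsilon\big)=\exp\big(-U^\varepsilon(t,x,v)/\varepsilon^2\big).
$$
The phase should lose its dependence on the fast variables $x$ and $v/|v|$. At large speed, collisions act on radial functions as $2r^{-3}(\partial_r^2+r\partial_r)$. If the tail is initially empty, the formal limit is therefore
$$
\partial_tU+\frac2{r^3}\,\partial_rU\,(\partial_rU-r)=0,\qquad U(0,r)=\frac{r^2}2 . \tag{2}
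$$
The stationary solution $r^2/2$ would describe a core that never thermalizes. The relevant solution is built from excursions that leave $r=0$ at time zero and return later. Put
$$
\theta(\tau)=\int_{-1}^\tau(1-z^2)^2dz,\qquad t=R^3\theta(\tau),\qquad r=R(1-\tau^2).
$$
Then $R>0$ and $\tau\in(-1,1)$ are coordinates on $\{0<r^3<6t\}$, see Step 1 below. For $r^3\ge6t$ we set $R=\infty$ and $\tau=-1$. Define
$$
\Phi=\frac{3t}{4R}-\frac{\tau r^2}4,\qquad U=\Phi+\frac{r^2}4,\qquad \sigma=U(1,0)=\Big(\frac9{20}\Big)^{1/3}. \tag{3}
$$

**Theorem 1.1.** *Let $f$ be a regular solution of (1) such that $f(0)\le C_0M^\beta$ for some $\beta>1$. Assume either that $f$ does not depend on $x$, or that $\delta(t)\to0$ as $t\to\infty$. Then, for every $p\in[1,\infty]$,*
$$
\lim_{t\to\infty}\frac{\log\|f(t)-M\|_{L^p}}{t^{2/3}}=-\Big(\frac9{20}\Big)^{1/3},\qquad
\lim_{t\to\infty}\frac{\log H(t)}{t^{2/3}}=-\Big(\frac95\Big)^{1/3}. \tag{4}
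$$
*Moreover, for every $\eta\in(0,1)$,*
$$
|f-M|(t,x,v)\le C_\eta\, e^{-(1-\eta)U(t,|v|)}, \tag{5}
$$
*and for $0\le y<6^{1/3}$ and $y'>y$,*
$$
\lim_{t\to\infty}t^{-2/3}\log\iint_{y<|v|t^{-1/3}<y'}|f-M|\,dx\,dv=-U(1,y). \tag{6}
$$

By [14], the theorem applies to every normalized datum $0\le f_0\in C_c^\infty(\mathbb R^3)$, however far from equilibrium. The rates do not depend on the datum. Notice that $\|f-M\|_{L^1}^2=H^{2^{1/3}+o(1)}$, so Pinsker's inequality loses a power along these solutions. For large inhomogeneous data, regularity and convergence remain assumptions.

The rate of relaxation for (1) has a long history. Near equilibrium, Guo [15] constructed global solutions, and Strain and Guo [20] proved a bound $e^{-\lambda t^{2/3}}$ with an unspecified $\lambda>0$, see also [7, 12]. Desvillettes and Villani [11] obtained decay faster than any power for uniformly smooth solutions of inhomogeneous kinetic equations. For large homogeneous data, stretched exponential bounds with smaller exponents are due to Carrapatoso, Desvillettes and He [6] and to Carrapatoso and Mischler [7]. For the Boltzmann equation with soft potentials, Carlen, Carvalho and Lu [5] derived lower bounds from heavy initial tails. To our knowledge, the optimal constant was not known for (1), nor was a matching lower bound for compactly supported data. Cutting off $M$ at a large speed and renormalizing gives small data, so Theorem 1.1 also shows that the exponent $2/3$ of [20] is optimal.

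The slow filling of the tail was described formally and numerically in [17, 18]. For a linear one-dimensional diffusion with weak confinement, a formal large deviation analysis of the same kind appears in [9].

Our starting point is the idea of Bouin and Calvez [2], see also [3]. One takes the logarithm at the kinetic level, obtains a phase free of the fast variables, and corrects test functions by solving an eigenvalue equation. Their proof rests on the maximum principle, whereas here the equation is nonlinear and $f-M$ has no sign. For the upper bound we use the phase as an exponential weight, in the manner of Agmon [1] and Davies [8]. For the lower bound we use the corrected test function in duality.

Three extensions are not treated here.

1. If the initial tail is hotter than $M$, the initial condition in (2) changes, and the rate should depend on the datum.
2. For kernels of size $|z|^{\gamma+2}$ with $-3<\gamma<-2$, the same scaling argument predicts the exponent $2/|\gamma|$.
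3. The subleading terms in (4) would require the next order of the phase.

## 2. Proof of Theorem 1.1

We first collect the properties of the phase and some bounds on $f$. We then prove (5). The last two steps give the lower bounds, first for the entropy and then on each shell.

**Step 1. The phase.**

**Lemma 2.1.** *The function $\Phi$ is $C^1$ for $t,r>0$, satisfies $\Phi(\mu^3t,\mu r)=\mu^2\Phi(t,r)$, and*
$$
\partial_t\Phi=\frac1{2R},\qquad\partial_r\Phi=-\frac{\tau r}2,\qquad \partial_t\Phi+\frac2{r^3}(\partial_r\Phi)^2=\frac1{2r}. \tag{7}
$$
*The function $U$ is nondecreasing in $r$, and*
$$
\max(\sigma t^{2/3},r^2/2)\le U\le\sigma t^{2/3}+r^2/2. \tag{8}
$$
*For $0<t<T$,*
$$
\Phi(t,r)+\Phi(T-t,r)\ge\sigma T^{2/3}. \tag{9}
$$
*Equality holds only at $r=R(1-\tau^2)$, where $R$ and $\tau$ are determined by $T=16R^3/15$ and $t=R^3\theta(\tau)$.*

**Proof.** The logarithmic derivative of $r/t^{1/3}=(1-\tau^2)\theta^{-1/3}$ has the sign of $-6\tau\theta-(1-\tau^2)^3$. This expression vanishes at $\tau=-1$ and has derivative $-6\theta<0$. Hence $r/t^{1/3}$ decreases from $6^{1/3}$ to $0$, and $(R,\tau)$ are indeed coordinates.

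Differentiating $\Phi=R^2(3\theta-\tau(1-\tau^2)^2)/4$ gives $d\Phi=dt/(2R)-(\tau r/2)\,dr$. These derivatives are continuous across $r^3=6t$, and (7) follows. Since $\theta(1)=16/15$, we have $U(t,0)=\sigma t^{2/3}$. Then (8) follows from $0\le\partial_rU\le r$ and $\partial_tU\ge0$.

The $r$-derivative of the left side of (9) is $-r\,(\tau(t,r)+\tau(T-t,r))/2$. It changes sign exactly once, from negative to positive. As $\theta(\tau)+\theta(-\tau)=16/15$, this happens at the stated point, where the value is $3T/(4R)=\sigma T^{2/3}$. $\square$

**Step 2. Coefficients and first bounds.**

Write $u=f-M=Mh$, $A=a*M$ and $m(r)=\int_{|v|<r}M$. Since $\nabla\cdot a=-2z/|z|^3$, Newton's theorem gives
$$
Av=-\nabla\cdot A=\frac{2m(r)}{r^3}\,v .
$$
On $v^\perp$, the eigenvalue of $A$ is comparable to $\langle v\rangle^{-1}$. It follows that $A(v)$ and $A(v')$ are comparable quadratic forms when $|v-v'|\le1$. Also $A\le I$.

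Let $n(t)=\sup_x\|\langle v\rangle^4u\|_{L^2_v}$, so that $n\le C\delta$. We have $a\ge0$ and $a(v-w)v=a(v-w)w$. Estimating the radial and tangential parts separately, we get
$$
-CnA\le a*u\le CnA,\qquad |(\nabla\cdot a)*u|\le C\delta\langle v\rangle^{-2}. \tag{10}
$$
The right side of (1) equals $(a*f):D^2f+8\pi f^2$. Therefore
$$
\partial_tu+v\cdot\nabla_xu=(a*f):D^2u+8\pi(f+M)u+(a*u):D^2M . \tag{11}
$$

**Lemma 2.2.** *Suppose that $f$ is bounded and $n(t)\to0$. For large $t$ and $\rho\in(0,1]$,*
$$
|u(t,x,v)|\le\sup_{t-1\le s\le t}\Big(C_\rho\langle v\rangle^3\|u(s)\|_{L^2(\mathbb T^3\times B(v,1))}+C\rho^2e^{|v|}M(v)\,n(s)\Big).
$$

**Proof.** We use the local bound of [13]. It concerns nonnegative subsolutions $g$ of
$$
\partial_sg+w\cdot\nabla_\xi g=\nabla_w\cdot(B\nabla_wg)+b\cdot\nabla_wg+F
$$
in the unit kinetic cylinder, with $B$ bounded and uniformly elliptic and $b$ bounded. It states that $g\le C(\|g\|_{L^2}+\|F\|_\infty)$ in the half cylinder.

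For large times, $A/2\le a*f\le2A$ by (10). Moreover $|(\nabla\cdot a)*f|\le C\langle v\rangle^{-2}$. To see this, use the weighted $L^2$ bound on $f$ for $|v-w|>1$, and interpolate it with the $L^\infty$ bound to get an $L^4$ bound for $|v-w|<1$.

As in [4], consider (11) in the variables $(s,\xi,w)$ that parametrize
$$
\big(t+\rho^2s,\ x+\rho^2sv+\rho^3A(v)^{1/2}\xi,\ v+\rho A(v)^{1/2}w\big).
$$
The diffusion becomes uniformly elliptic, the drift is bounded, and the source is at most $C\rho^2e^{|v|}M(v)n$. The bounded zeroth order coefficient is removed by a factor $e^{-Cs}$. Apply the local bound to the positive and negative parts of the solution. Since $\det A\ge c\langle v\rangle^{-5}$, the claim follows. $\square$

Let us check that $\delta(t)\to0$ when $f$ does not depend on $x$. We use three known results.

- The Fisher information is nonincreasing [14]. By Sobolev's inequality, $f$ is bounded in $L^3$ for $t\ge1$.
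- If all initial moments are finite, each moment grows at most linearly, and $H$ decays faster than any power of $t$ [6].
- Bounds on the mass, energy, entropy and $\|\langle v\rangle^kf\|_{L^2}$, for $k$ large enough, give a uniform $L^\infty$ bound for $t\ge1$ [19].

The first two, with Pinsker's and Hölder's inequalities, yield $\|\langle v\rangle^ku\|_{L^2}\to0$ for all $k$. The third shows that $f$ is bounded, and Lemma 2.2 gives $\delta\to0$. From now on we assume only that $\delta\to0$.

**Lemma 2.3.** *There are $C,K$ such that $f\le C\exp\big(K(1+t)^{2/3}-\beta r^2/2\big)$ for all $t\ge0$.*

**Proof.** As $\delta$ is bounded, (10) shows that the operator $(a*f):D^2+8\pi f$ maps $M^\beta$ to a function at most $C\langle v\rangle^{-1}M^\beta$. For large $K$, the proposed bound is thus a supersolution in $\{r^3\ge1+t\}$. For large $C$ and $K$, it exceeds $f$ in $\{r^3\le1+t\}$ and at $t=0$. The maximum principle applies. $\square$

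By interpolation on unit balls, $h$ and its derivatives in $(x,v)$ are bounded on bounded time intervals. This justifies the integrations by parts below.

**Step 3. The upper bound.**

Let $(\cdot,\cdot)$ be the scalar product of $L^2(M\,dv)$, and $\|\cdot\|$ the norm of $L^2(M\,dx\,dv)$. Let $\Pi$ be the orthogonal projection onto the span of $1,v,|v|^2$, and put $\varphi^\perp=\varphi-\Pi\varphi$. Define
$$
Z(\varphi)^2=A\nabla\varphi\cdot\nabla\varphi+\langle v\rangle^{-1}\varphi^2,\qquad|\varphi|_*^2=\int MZ(\varphi)^2dv,\qquad\|\varphi\|_*^2=\int|\varphi|_*^2\,dx .
$$
Equation (1) reads
$$
(\partial_th+v\cdot\nabla_xh,\varphi)=-D(h,\varphi)-N(h,\varphi). \tag{12}
$$
Here $D=D_0-\mathcal K$ is symmetric, and
$$
D_0(g,\varphi)=\int MA\nabla g\cdot\nabla\varphi,\qquad \mathcal K(g,\varphi)=\iint M(v)M(w)\,a(v-w)\nabla g(w)\cdot\nabla\varphi(v),
$$
$$
N(g,\varphi)=\int M\big((a*u)\nabla g-g\,b\big)\cdot\nabla\varphi,\qquad b=(\nabla\cdot a)*u+(a*u)v .
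$$
By (10), $|A^{-1/2}b|\le C\delta\langle v\rangle^{-1/2}$, and hence
$$
|N(g,\varphi)|\le C\delta\int MZ(g)Z(\varphi)\,dv. \tag{13}
$$
We recall the coercivity estimate of [10, 15]:
$$
D(\varphi,\varphi)=D(\varphi^\perp,\varphi^\perp)\ge c|\varphi^\perp|_*^2. \tag{14}
$$
We need a version with the exact constant at large speeds.

**Lemma 2.4.** *Let $V=1/(2\max(r,r_1))$ and $\eta\in(0,1)$. If $r_1$ is large enough, then $D(\varphi,\varphi)\ge(1-\eta/2)\int MV\varphi^2$ whenever $\Pi\varphi=0$.*

**Proof.** Expanding $\int M|A^{1/2}(\nabla\varphi-\varphi v/2)|^2\ge0$ gives
$$
D_0(\varphi,\varphi)\ge\int M\varphi^2\Big(\frac m{2r}-4\pi M\Big). \tag{15}
$$
The form $\mathcal K$ is compact for $|\cdot|_*$. Indeed, as a form in $\sqrt M A^{1/2}\nabla\varphi$, its kernel is
$$
\sqrt{M(v)M(w)}\,A(v)^{-1/2}a(v-w)A(w)^{-1/2},
$$
which is square integrable.

If the lemma fails, there are radii tending to infinity, with potentials $V_j$, and functions $\varphi_j$ such that $\Pi\varphi_j=0$, $\int MV_j\varphi_j^2=1$ and $D(\varphi_j,\varphi_j)<1-\eta/2$. By (14), a subsequence converges weakly to some $\varphi$. The differences $g_j=\varphi_j-\varphi$ tend to zero in $L^2_{\rm loc}$. The potential in (15) is bounded, and equals $1/(2r)+o(1/r)$ at infinity. Thus
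$$
D(\varphi_j,\varphi_j)\ge D(g_j,g_j)-o(1)\ge D_0(g_j,g_j)-o(1)\ge\int MV_jg_j^2-o(1).
$$
Since $\int MV_j\varphi^2\to0$, the right side tends to $1$. This is a contradiction. $\square$

**Proposition 2.5.** *For each $\eta\in(0,1)$ there is $t_0$ such that*
$$
\sup_{t\ge0}\|e^{(1-\eta)\Phi}h\|^2+\int_{t_0}^\infty\!\!\iint Me^{2(1-\eta)\Phi}Z(h)^2\,dx\,dv\,dt<\infty. \tag{16}
$$

**Proof.** Set $\Psi=(1-\eta)\Phi(t,\max(r,r_1))$ and $\varphi=e^\Psi h$. In this proof, $o(1)$ refers to $r_1\to\infty$ at fixed $\eta$, uniformly in $t$. By (7),
$$
|\nabla\Psi|\le(1-\eta)r/2,\qquad 0\le\partial_t\Psi,\qquad\partial_t\Psi+A\nabla\Psi\cdot\nabla\Psi\le(1-\eta)V. \tag{17}
$$
In particular $Z(e^{\pm\Psi}g)\le Ce^{\pm\Psi}Z(g)$ for any $g$.

Test (12) with $e^{2\Psi}h$ and integrate in $x$. The transport term vanishes, and
$$
D_0(h,e^{2\Psi}h)=D_0(\varphi,\varphi)-\int M\varphi^2A\nabla\Psi\cdot\nabla\Psi .
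$$
Write $\mathcal K(h,e^{2\Psi}h)$ as a form in $\sqrt MA^{1/2}(\nabla\varphi\pm\varphi\nabla\Psi)$. Its kernel is that of Lemma 2.4 multiplied by $e^{\Psi(v)-\Psi(w)}$, and is bounded by
$$
C\langle v\rangle^{3/2}\langle w\rangle^{3/2}|v-w|^{-1}e^{-\eta(|v|^2+|w|^2)/4}.
$$
On $\{|v|,|w|\le r_1\}$ the integrand coincides with that of $\mathcal K(\varphi,\varphi)$. Outside this set, the $L^2$ norm of the kernel is $o(1)$. Together with (13) and (17), this gives
$$
\frac12\frac d{dt}\|\varphi\|^2\le(1-\eta)\iint MV\varphi^2-\int D(\varphi,\varphi)\,dx+(o(1)+C\delta)\|\varphi\|_*^2 .
$$
As $V\le1/(2r_1)$, replacing $\varphi$ by $\varphi^\perp$ in the first integral costs $o(1)\|\varphi\|_*^2$. Lemma 2.4 and (14) then yield
$$
\frac12\frac d{dt}\|\varphi\|^2\le-c\eta\|\varphi^\perp\|_*^2+(o(1)+C\delta)\|\varphi\|_*^2. \tag{18}
$$

To control $\Pi\varphi$, we use Kawashima's lemma [16]. Let $P$ be the orthogonal projection onto the span of $1,v_i,v_iv_j,v_i|v|^2$. On this space there are real antisymmetric operators $\mathcal S(\omega)$, linear in $\omega\in S^2$, such that
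$$
\operatorname{Re}\big(\mathcal S(\omega)P(v\cdot\omega)W,W\big)\ge c|\Pi W|^2-C|W^\perp|^2 .
$$
Let $W_k=P\hat h_k$, where $\hat h_k$ are the Fourier coefficients in $x$, and define the real quadratic form
$$
G(h)=\sum_{k\ne0}|k|^{-1}\big(-i\mathcal S(k/|k|)W_k,W_k\big).
$$
The conservation laws give $\Pi\hat h_0=0$. Applying $P$ to (12) and using Young's inequality, we obtain
$$
\frac d{dt}G(h)\le-c\|\Pi h\|^2+C\sum_j\|(h^\perp,e_j)\|_{L^2_x}^2+C\sum_j\|N(h,e_j')\|_{L^2_x}^2 .
$$
The sums are finite, the $e_j'$ are polynomials, and the $e_j$ have polynomial growth.

Put $\tilde h=e^{\Psi(t,r_1)}h$. Then $\tilde h=\varphi$ for $r\le r_1$, and $|\tilde h|\le e^{(1-\eta)r^2/4}|\varphi|$. Hence $(\tilde h-\varphi,e)$ is bounded by $o(1)\,(\int M\langle v\rangle^{-1}\varphi^2)^{1/2}$ for each $e$ of polynomial growth. Also $|N(\tilde h,e'_j)|\le C_\eta\delta|\varphi|_*$ and $\partial_t\Psi(t,r_1)=o(1)$. For large $r_1$ it follows that $|G(\tilde h)|\le C\|\varphi\|^2$ and
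$$
\frac d{dt}G(\tilde h)\le-c\|\Pi\varphi\|^2+C\|\varphi^\perp\|_*^2+(o(1)+C_\eta\delta^2)\|\varphi\|_*^2. \tag{19}
$$

Choose $\vartheta>0$ small in terms of $\eta$, then $r_1$ large, and finally $t_0$ large. The functional $\frac12\|\varphi\|^2+\vartheta G(\tilde h)$ is equivalent to $\|\varphi\|^2$. By (18) and (19), its derivative is at most $-c_\eta\|\varphi\|_*^2$ for $t\ge t_0$. On $[0,t_0]$, $\|\varphi\|$ is bounded by Lemma 2.3. Since $\Psi-(1-\eta)\Phi$ is bounded, (16) follows. $\square$

We now prove (5). In what follows $\eta>0$ is arbitrary and may change from line to line. By (16), the norm $\|e^{(1-\eta)U}u\|_{L^2}$ is bounded in time. Lemma 2.2 with a small $\rho$, and (8), give for large $t$
$$
\delta(t)\le C_\eta e^{-(1-\eta)\sigma t^{2/3}}+\tfrac14\sup_{[t-1,t]}\delta .
$$
For large $t$, the exponential varies by a factor less than $2$ on $[t-1,t]$. The last term can therefore be absorbed:
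$$
\delta(t)\le C_\eta e^{-(1-\eta)\sigma t^{2/3}}. \tag{20}
$$
Apply Lemma 2.2 again, with $\rho=1$. The phase $U$ varies by $O(\langle v\rangle)$ on $[t-1,t]\times B(v,1)$. Using (8) and (20), we get (5) for large times. For bounded times, (5) follows from Lemma 2.3.

Estimate (5) gives the upper bounds for the $L^p$ norms and in (6). Finally $H\le\|h\|^2$, and (9) with $T=2t$ shows that $2\min_r\Phi(t,r)=\sigma(2t)^{2/3}$. Hence (16) gives the upper bound for $H$, because $2^{2/3}\sigma=(9/5)^{1/3}$.

**Step 4. A corrected test function.**

Let $\bar h=\int h\,dx$.

**Proposition 2.6.** *Both $H(t)$ and $\|\bar h(t)\|^2$ are at least $\exp\big(-(\sigma+o(1))(2t)^{2/3}\big)$ as $t\to\infty$.*

**Proof.** Fix $\alpha\in(0,1/2)$. Constants may depend on $\alpha$, but not on $t$. For large $t$, define $L$ by $t=(1-\alpha)\theta(-\alpha)L^3$, so that $t\le8L^3/15$. Set
$$
\lambda=\frac1{2L},\qquad L_\alpha=(1-\alpha^2)L,\qquad S(r)=\int_0^r\frac\rho2\sqrt{1-\rho/L}\,d\rho\le\frac2{15}L^2 .
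$$
By (7), $\Phi(s,r)=\lambda s+S(r)$ on the curve $\{R=L,\ \tau\le0\}$. This curve reaches $r=L_\alpha$ at time $\theta(-\alpha)L^3$. At earlier times, $R(s,L_\alpha)>L$, so $\partial_s\Phi(s,L_\alpha)<\lambda$. By homogeneity,
$$
\Phi(s,L_\alpha)-\lambda s-S(L_\alpha)\ge cL^2\qquad(0\le s\le t). \tag{21}
$$

*The test function.* We correct the function $\exp(r^2/4+S)$ into an exact radial solution of
$$
\mathcal L_0\psi=-\lambda\psi,\qquad\text{where } \mathcal L_0=M^{-1}\nabla\cdot(MA\nabla).
$$
The equation for $q=\psi'/\psi$ is
$$
q'+q^2-\Big(r+\frac1r-\frac{m'}m\Big)q+\frac{r^3}{4Lm}=0 .
$$
The function $q_0=r/2+S'$ solves $q_0^2-rq_0+r^3/(4L)=0$. Thus $z=q-q_0$ satisfies, for $1\le r\le L_\alpha+1$,
$$
z'=-\big(r\sqrt{1-r/L}+z+O(1)\big)z+O(1).
$$
The square root is at least $\alpha/2$. Choose $r_2=r_2(\alpha)$ large, and impose $z(r_2)=0$ and $\psi(r_2)=1$. Then $|z|\le1$ on $[r_2,L_\alpha+1]$. On this interval,
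$$
0<\psi\le Ce^{r^2/4+S+r}\le Ce^r/M,\qquad|\psi'|\le Cr\psi,\qquad|\psi''|\le Cr^2\psi. \tag{22}
$$
As $L\to\infty$, $\psi$ converges locally uniformly to a function $\psi_\infty$ with $\psi_\infty'=c\,r/(mM)$ and $c>0$. In particular $M\psi_\infty\to c$ at infinity.

Let $\chi$ be a radial cutoff with values in $[0,1]$ and uniformly bounded derivatives, equal to $1$ on $[r_2+1,L_\alpha]$ and supported in $[r_2,L_\alpha+1]$. Define
$$
J(s)=e^{\lambda s}\iint u(s)\,\chi\psi\,dx\,dv .
$$
Because $\beta>1$, the integral $\iint f(0)\chi\psi$ is bounded as $L\to\infty$. By Fatou's lemma, $\int M\chi\psi\to\infty$. Hence $J(0)\to-\infty$.

*The variation of $J$ is bounded.* The weak form of (1) gives
$$
e^{-\lambda s}J'=\iint u\,(\mathcal L_0+\lambda)(\chi\psi)+\iint f\Big[(a*u):D^2(\chi\psi)+2\big((\nabla\cdot a)*u\big)\cdot\nabla(\chi\psi)\Big].
$$
The first integrand is supported in the two shells where $\chi$ varies. By (10) and (22),
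$$
e^{-\lambda s}|J'|\le C\delta(s)\Big(1+\iint\frac fM\,e^r\Big)+C\iint_{L_\alpha<r<L_\alpha+1}|u|\psi. \tag{23}
$$
For a large fixed $K'$, Lemma 2.3 gives $f/M\le Ce^{-(\beta-1)r^2/4}$ when $r^3\ge K'(1+s)$. In the remaining region, (5) and (8) give $f/M\le C_\eta e^{\eta r^2/2}$. Thus $\iint(f/M)e^r\le C_\eta e^{\eta s^{2/3}}$ for every $\eta>0$.

For $s\le t$ we have $\lambda s\le s^{2/3}/2$, while $\sigma>3/4$. By (20), the first term of (23), multiplied by $e^{\lambda s}$, has an integral over $[0,t]$ that is bounded independently of $t$. By (5), (21) and (22), the second term multiplied by $e^{\lambda s}$ is at most
$$
C_\eta\exp\big(-cL^2+C\eta L^2+CL\big).
$$
For small $\eta$, its integral over $[0,t]$ tends to zero. Therefore $J(t)\le-1$ for large $t$.

*Conclusion.* We have $\lambda t\le4L^2/15$ and $\|\chi\psi\|\le\exp(2L^2/15+CL)$. Since $\chi\psi\ge0$, the Cauchy–Schwarz inequality gives
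$$
\min\big(\|h_-(t)\|,\|\bar h(t)\|\big)\ge\exp\big(-\tfrac25L^2-CL\big),
$$
where $h_-$ is the negative part of $h$. Moreover $H\ge\frac12\|h_-\|^2$, since $g\log g-g+1\ge\frac12(1-g)_+^2$. As $\alpha\to0$, $L^3/t\to15/8$, and $\frac45(15/8)^{2/3}=2^{2/3}\sigma$. $\square$

This proves the second limit in (4).

**Step 5. The lower bound on each shell.**

Fix $y\in(0,6^{1/3})$. Let $(R,\tau)$ be the coordinates of the point $(t,r)$ with $r=yt^{1/3}$, and put $T=16R^3/15$. The ratio $t/T\in(0,1)$ does not depend on $t$, and equality holds in (9) at this point. Consider
$$
Q(s)=\big(\bar h(s),\bar h(T-s)\big).
$$
Average (12) in $x$. The transport term disappears. By the symmetry of $D$, only the two terms involving $N$ remain in $Q'$.

For $s$ between $t$ and $T/2$, both $s$ and $T-s$ are at least $cT$. We use (13), (9), the time integral in (16), and (20). They give
$$
|Q(t)-Q(T/2)|\le C_\eta\,e^{-(1-\eta)\sigma T^{2/3}}\sup_{s\ge cT}\delta(s)\le Ce^{-(\sigma+c')T^{2/3}}
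$$
for some $c'>0$, once $\eta$ is small. Since $Q(T/2)=\|\bar h(T/2)\|^2$, Proposition 2.6 yields
$$
Q(t)\ge e^{-(\sigma+o(1))T^{2/3}}. \tag{24}
$$

Let $\Sigma=\{v:\ |\,|v|t^{-1/3}-y|<\nu\}$ with $\nu>0$ small. Outside $\Sigma$, the left side of (9) exceeds $(\sigma+c_\nu)T^{2/3}$, by Lemma 2.1 and homogeneity. By (16) with $\eta$ small, the contribution of this region to $Q(t)$ is negligible compared with (24). Thus
$$
\iint_\Sigma|u(t)|\,dx\,dv\ \cdot\ \sup_\Sigma|\bar h(T-t)|\ge e^{-(\sigma+o(1))T^{2/3}} .
$$
By (5), the supremum is at most
$$
C_\eta\exp\big(-\Phi(T-t,r)+r^2/4+C(\nu+\eta)t^{2/3}\big).
$$
Since $\Phi(t,r)+\Phi(T-t,r)=\sigma T^{2/3}$, we obtain, after letting $\eta\to0$,
$$
\liminf_{t\to\infty}t^{-2/3}\log\iint_\Sigma|u(t)|\,dx\,dv\ge-U(1,y)-C\nu .
$$
The shell in (6) contains such sets $\Sigma$, arbitrarily thin and arbitrarily close to its inner boundary. By continuity of $U$, this proves (6).

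Finally, take $y=0$ and $y'=1$ in (6). The corresponding ball has volume $O(t)$, so Hölder's inequality gives the lower bound for every $L^p$ norm in (4). $\square$

## References

1. S. Agmon, *Lectures on exponential decay of solutions of second-order elliptic equations*, Princeton University Press, 1982.
2. E. Bouin, V. Calvez, A kinetic eikonal equation, C. R. Math. Acad. Sci. Paris 350 (2012).
3. E. Bouin, V. Calvez, E. Grenier, G. Nadin, Large scale asymptotics of velocity-jump processes and non-local Hamilton–Jacobi equations, arXiv:1607.03676.
4. S. Cameron, L. Silvestre, S. Snelson, Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).
5. E. Carlen, M. Carvalho, X. Lu, On strong convergence to equilibrium for the Boltzmann equation with soft potentials, J. Stat. Phys. 135 (2009).
6. K. Carrapatoso, L. Desvillettes, L. He, Estimates for the large time behavior of the Landau equation in the Coulomb case, Arch. Ration. Mech. Anal. 224 (2017).
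7. K. Carrapatoso, S. Mischler, Landau equation for very soft and Coulomb potentials near Maxwellians, Ann. PDE 3 (2017).
8. E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, Amer. J. Math. 109 (1987).
9. L. Defaveri, E. Barkai, D. Kessler, Stretched-exponential relaxation in weakly confined Brownian systems through large deviation theory, Phys. Rev. E 109 (2024).
10. P. Degond, M. Lemou, Dispersion relations for the linearized Fokker–Planck equation, Arch. Ration. Mech. Anal. 138 (1997).
11. L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, Invent. Math. 159 (2005).
12. R. Duan, S. Liu, S. Sakamoto, R. Strain, Global mild solutions of the Landau and non-cutoff Boltzmann equations, Comm. Pure Appl. Math. 74 (2021).
13. F. Golse, C. Imbert, C. Mouhot, A. Vasseur, Harnack inequality for kinetic Fokker–Planck equations with rough coefficients and application to the Landau equation, Ann. Sc. Norm. Super. Pisa 19 (2019).
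14. N. Guillen, L. Silvestre, The Landau equation does not blow up, Acta Math. 234 (2025).
15. Y. Guo, The Landau equation in a periodic box, Comm. Math. Phys. 231 (2002).
16. S. Kawashima, The Boltzmann equation and thirteen moments, Japan J. Appl. Math. 7 (1990).
17. W. MacDonald, M. Rosenbluth, W. Chuck, Relaxation of a system of particles with Coulomb interactions, Phys. Rev. 107 (1957).
18. I. Potapenko, A. Bobylev, C. de Azevedo, A. de Assis, Relaxation of the distribution function tails for gases with power-law interaction potentials, Phys. Rev. E 56 (1997).
19. L. Silvestre, Upper bounds for parabolic equations and the Landau equation, J. Differential Equations 262 (2017).
20. R. Strain, Y. Guo, Exponential decay for soft potentials near Maxwellian, Arch. Ration. Mech. Anal. 187 (2008).
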